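# Rational function progressions of arbitrary length in prime fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Gowers norm control for progressions $x+P_0(y),\dots,x+P_k(y)$ of any length in $\mathbb F_p$, where the $P_i$ are rational functions whose poles are $\mathbb F_p$-rational and satisfy a separation condition. For linearly independent functions we deduce the expected asymptotic count. For functions with one pole each we deduce a Bergelson–Leibman theorem with no independence assumption.

## 1. Introduction

For $P=(P_0,\dots,P_k)$ in $\mathbb F_p(y)$ and $f_i:\mathbb F_p\to\mathbb C$, put
$$\Lambda_P(f_0,\dots,f_k)=\mathbb E_{x,y\in\mathbb F_p}\prod_{i=0}^k f_i(x+P_i(y)).$$
Undefined terms are omitted from all averages.

### Previous results

Polynomial progressions are covered qualitatively by Bergelson and Leibman [BL]. For linearly independent polynomials, Peluse [Pe] proved an asymptotic formula with a power saving. Kuca [Ku] and He and Shao [HS] extended it to higher dimensions. These proofs use PET induction, which fails for rational functions because differencing creates new poles.

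Bourgain and Chang [BC] treated $x,x+y,x+1/y$ and asked about other rational functions. Hong and Lim [HL] settled the three-term case: if $P_0=0$ and $1,P_1,P_2\in\mathbb Q(y)$ are linearly independent, then $\Lambda_P=\prod\mathbb Ef_i+O(p^{-1/10})$ for $1$-bounded $f_i$. They posed the problem of longer progressions. Lim [Li] extended their method to three-point corners in $\mathbb F_p^2$.

For four or more terms, the only result I know is due to Hong [Ho]. It treats $P_i=Q_i\circ\varphi$, with linearly independent polynomials $Q_i$ and a single rational function $\varphi$, by reduction to a weighted polynomial progression.

### New results

Call a family $P_0,\dots,P_k$ of rational functions over a field $L$ **admissible** if:

1. all poles lie in $\mathbb P^1(L)$;
2. after some reordering, for each $i\ge1$ the functions $P_i-P_0,\dots,P_i-P_{i-1}$ have a common pole.

Subfamilies of admissible families are admissible. Condition 2 holds if some point is a pole of all the differences. It also holds if each $P_i$ has at most one pole and no difference is constant.

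**Theorem A.** For all $k,d\ge1$ and $\varepsilon>0$ there are $s$, $p_0$ and $\delta>0$ with the following property. Let $p\ge p_0$, let $P$ be admissible over $\mathbb F_p$ with degrees at most $d$, and let the $f_i$ be $1$-bounded. If $\min_i\|f_i\|_{U^s}\le\delta$, then $|\Lambda_P(f_0,\dots,f_k)|\le\varepsilon$.

In the next two theorems the $f_i$ are $1$-bounded, degrees are at most $d$, and $o(1)$ tends to zero as $p\to\infty$ at a rate depending only on $k,d$.

**Theorem B.** If $P$ is admissible over $\mathbb F_p$, $P_0=0$, and $1,P_1,\dots,P_k$ are linearly independent, then
$$\Lambda_P(f_0,\dots,f_k)=\prod_{i=0}^k\mathbb Ef_i+o(1).$$

For example, a set of density $\delta$ contains $(\delta^5+o(1))p^2$ progressions
$$x,\quad x+y,\quad x+y^2,\quad x+1/y,\quad x+1/y^2.$$
It also contains $(\delta^{k+1}+o(1))p^2$ progressions $x,x+\frac1{y+1},\dots,x+\frac1{y+k}$. To my knowledge, even the existence of these progressions in dense sets was unknown beyond three terms.

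Put $u_\infty(y)=y$, and $u_a(y)=1/(y-a)$ for $a\in\mathbb F_p$.

**Theorem C.** Let $Q_1,\dots,Q_k\in\mathbb F_p[u]$, and let $a_1,\dots,a_k\in\mathbb P^1(\mathbb F_p)$, not necessarily distinct. With one independent variable $y_a$ for each distinct point $a$,
$$\mathbb E_{x,y}f_0(x)\prod_{j=1}^kf_j\big(x+Q_j(u_{a_j}(y))\big)=\mathbb E_{x,(y_a)}f_0(x)\prod_{j=1}^kf_j\big(x+Q_j(y_{a_j})\big)+o(1).$$

**Corollary D.** Let $Q_1,\dots,Q_k\in\mathbb Z[u]$ vanish at $0$, and let $\delta>0$. There is $c>0$ such that, for all large $p$, all $a_j\in\mathbb P^1(\mathbb F_p)$ and all $A\subset\mathbb F_p$ with $|A|\ge\delta p$, at least $cp^2$ pairs $(x,y)$ have $x$ and every $x+Q_j(u_{a_j}(y))$ in $A$.

**What is not proved.** The argument gives no rate of convergence. It does not cover inadmissible families such as $(0,y,1/y,y+1/y)$. For a fixed family over $\mathbb Q$ satisfying condition 2, it covers all large primes if the poles are rational. Otherwise it covers the large primes that split completely in the field generated by the poles.

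### Method

As in [HL] and [Li], we first obtain Gowers norm control and finish by degree lowering.

They obtain this control from a dimension estimate for one explicit variety. Here we show that a minimal failure of Gowers norm control forces exact multiplicative relations between unimodular functions (§§3–4). These relations generate a module over a commutative ring (§5). Comparing poles then gives incompatible upper and lower bounds for its rank (§6).

The auxiliary σ-algebras of §2 are inspired by the extensions of Austin [Au] and Host [Hos]. Section 4 is a form of the Eckmann–Hilton argument, applied to arrays of a kind familiar from work on pairwise independent joinings and Rokhlin's multiple mixing problem.

### Notation

Write $e_p(x)=e^{2\pi ix/p}$ and $\Delta_hf(x)=f(x+h)\overline{f(x)}$. The norms $\|f\|_{U^s}$ increase with $s$.

A *cylinder product* in $\mathbf h=(h_1,\dots,h_s)$ is a product of $1$-bounded functions, each omitting some $h_m$. For such a product $b$, the Gowers–Cauchy–Schwarz inequality gives
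$$|\mathbb E_{\mathbf h}F(\mathbf h)b(\mathbf h)|^{2^s}\le\mathbb E_{\mathbf h^0,\mathbf h^1}\prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}F(\mathbf h^\omega).\tag{1}$$
Here $\mathcal C$ is conjugation and $\mathbf h^\omega=(h_m^{\omega_m})_m$. If $F(\mathbf h)=f(x+\sum h_m)$, the right side is $\|f\|_{U^s}^{2^s}$.

## 2. A limit space

Suppose Theorem A fails. Then there are primes $p_n\to\infty$, admissible families $P^{(n)}$ of bounded degree, and $1$-bounded $f_i^{(n)}$ with $|\Lambda|>\varepsilon$ and $\min_i\|f_i^{(n)}\|_{U^n}\le1/n$.

Fix a nonprincipal ultrafilter. The ultraproduct of the fields $\mathbb F_{p_n}$ has characteristic zero. The poles and partial fraction coefficients of the $P^{(n)}$ define an admissible family over a countable subfield $L$ of it.

Let $V$ be a countably infinite set of variables. Let $\Omega$ be the ultraproduct of the probability spaces $\mathbb F_{p_n}\times\mathbb F_{p_n}^V$, with Loeb measure and first coordinate $x$. An *internal function* is the ultralimit of a uniformly bounded sequence of functions of $x$ and a fixed finite set of variables. Its integral is the ultralimit of the averages.

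For $W\subset V$, let $\mathcal A(W)$ be the σ-algebra generated by the internal functions involving only $x$ and variables in $W$. These functions are dense in $L^2(\mathcal A(W))$. Put $\mathcal A^z=\mathcal A(V\setminus\{z\})$. For $u\in L(V)$, let $T^u$ be the measure-preserving shift $x\mapsto x+u$. It is defined almost everywhere because hypersurfaces are null.

A **base** consists of:

- a set $V_0\subset V$ of *bound* variables, whose complement, the set of *free* variables, is infinite;
- a set of pairs $(z,u)$, with $z\in V_0$ and $u\in L(z)$, containing $(h,h)$ for infinitely many $h$.

A *test function* is a finite product of functions $T^ug$, where $(z,u)$ is one of the pairs and $g$ is a $1$-bounded internal function not involving $z$. Let $\mathcal B$ be the σ-algebra generated by the test functions, and $E_{\mathcal B}$ the conditional expectation. Test functions span a dense subspace of $L^2(\mathcal B)$. Declaring finitely many more variables bound does not change $\mathcal B$.

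Let $K$ be the field generated over $L$ by the free variables. A *substitution* is an $L$-embedding $\sigma:K\to K$ that moves finitely many variables. Any algebraically independent finite tuple in $K$ is the image, under a substitution, of any tuple of distinct free variables of the same length.

A substitution acts on functions on $\Omega$ by composition with a dominant rational map. Off a hypersurface this map is boundedly many-to-one, so it pulls null sets back to null sets. If it is birational, it preserves measure.

**Lemma 1.** For every base:

(a) $E_{\mathcal B}$ commutes with substitutions, and with $T^v$ for $v\in K$.

(b) If $W\supset V_0$ and $f\in L^2(\mathcal A(W))$, then $E_{\mathcal B}f$ lies in the closed span of the test functions whose variables are in $W$.

(c) If $h$ is free, then $\mathcal A^h$ and $T^h\mathcal A^h$ are conditionally independent over $\mathcal B$.

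*Proof.* (a) Both kinds of map send test functions to test functions. This suffices for $T^v$, which is invertible and measure-preserving. For $\sigma$, partition the complement of a hypersurface into finitely many internal sets, defined by the free variables, on which the map is injective. Changing variables on each piece writes $\int(\sigma f)b$, for a test function $b$, as a finite sum of integrals $\int fb'$ with $b'$ a test function. So $E_{\mathcal B}f=0$ implies $E_{\mathcal B}\sigma f=0$.

(b) Subtracting a projection, assume $f$ is orthogonal to that span. Let $b$ be any test function and let $f'$ be internal with variables in $W$. Fixing suitable values of the other variables, for each $n$, gives a test function $b'$ with variables in $W$ and
$$\Big|\int f'b\Big|\le\Big|\int f'b'\Big|\le\|f-f'\|_2.$$
Letting $f'\to f$ gives $\int fb=0$.

(c) By (a) and (b), it suffices to show $\int f\,(T^hg)\,b=0$ when $f\in L^2(\mathcal A^h)$, $E_{\mathcal B}f=0$, $g$ is $1$-bounded, internal and does not involve $h$, and $b$ is a test function. Approximate $f$ by an internal $f'$ not involving $h$. Choose a pair $(h',h')$ of the base with $h'$ not occurring in $f',g,b$. Renaming $h$ as $h'$ fixes $f'$ and turns $(T^hg)b$ into a test function. Hence $|\int f'(T^hg)b|\le\|f-f'\|_2$. Let $f'\to f$. ∎

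**Proposition 2.** For every admissible family $P$ over $L$, every base, and every free variable $y$, the σ-algebras $T^{P_i(y)}\mathcal A^y$ are conditionally independent over $\mathcal B$.

*Deduction of Theorem A.* Take a base whose only pairs have the form $(h,h)$. One of the limit functions $f_i(x)$ has all Gowers norms zero. The change of variable $x\mapsto x-\sum h_m$ turns a test function $\prod_mT^{h_m}g_m$ into a cylinder product in $\mathbf h$. So (1) gives $E_{\mathcal B}f_i=0$. Proposition 2 then gives $\int\prod_jT^{P_j(y)}f_j=0$, a contradiction. ∎

We first need the polynomial case, which is Bergelson's PET argument [Be].

**Lemma 3.** Let $t$ be free, and let $K'$ be generated over $L$ by the other free variables. If $\mathcal Q\subset K'[t]$ is finite and its differences are nonconstant in $t$, then the $T^Q\mathcal A^t$, $Q\in\mathcal Q$, are conditionally independent over $\mathcal B$.

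*Proof.* Translate so that $0\in\mathcal Q$. Let $w_e$ count the distinct leading coefficients of the members of degree $e$. Induct on the weight $(\dots,w_2,w_1)$, ordered lexicographically. The case $\mathcal Q=\{0\}$ is trivial.

By approximation and by splitting off conditional means, it suffices to show $E_{\mathcal B}(f_0G_t)=0$, where
$$G_t=\prod_{Q\in\mathcal Q'}T^{Q(t)}f_Q,\qquad\emptyset\ne\mathcal Q'\subset\mathcal Q\setminus\{0\},\qquad E_{\mathcal B}f_Q=0.$$
Here $f_0$ and the $f_Q$ are $1$-bounded and involve finitely many free variables, not including $t$.

Take a fresh free variable $h$ and consider $G_t\overline{G_{t+h}}$. For each linear $Q$, of slope $c$, merge its two factors into $T^{Q(t)}(f_Q\overline{T^{ch}f_Q})$. This has conditional mean zero by Lemma 1. The remaining shifts have nonconstant differences. Subtract from all of them a member of $\mathcal Q'$ of least degree. This removes one leading coefficient in that degree and changes none in higher degrees, so the weight drops. By induction $E_{\mathcal B}(G_t\overline{G_{t+h}})=0$.

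Thus the $G_{t_m}$, for distinct fresh variables $t_m$, are conditionally orthogonal. Bessel's inequality gives $\sum_m|E_{\mathcal B}(f_0G_{t_m})|^2\le1$. All terms have the same integral, so they vanish. ∎

## 3. Reduction to a random measure

We prove Proposition 2 by induction on $k$, for all bases at once. For $k=1$, apply the substitution $y\mapsto P_1(y)-P_0(y)$ to Lemma 1(c). Now let $k\ge2$.

Give index $0$ to the last function in condition 2, and subtract it from all the functions. Move the common pole to $\infty$ by a Möbius substitution. Then
$$P_0=0,\qquad P_j=Q_j+R_j,\qquad 0\ne Q_j\in yL[y]\quad(1\le j\le k),\tag{2}$$
where $R_j$ has all its poles in $L$.

Fix internal $f_0,\dots,f_k$ not involving $y$, and declare their variables bound. Choose an $\mathcal A(V_0)$-measurable map $X:\Omega\to\Sigma=\{0,1\}^{\mathbb N}$ of which every $f_i$ is a function. Put $X_v=T^vX$ for $v\in K$.

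Let $z\ne y$ be free. For $J\subset\{0,\dots,k\}$, form a new base $\mathcal B_J$ by binding $z$ and adding the pairs $(z,P_j(z))$, $j\in J$. Let $g$ be a bounded function of $(X_{P_j(z)})_{j=0}^k$. By Lemma 1(b), $E(g\mid\mathcal B_J)$ is measurable for
$$\mathcal B\vee\bigvee_{j\in J}T^{P_j(z)}\mathcal A(V_0),$$
and it uses only countably many events of $\mathcal A(V_0)$. Adjoin these events to $X$, for all $J$ and a countable dense set of $g$, and repeat countably often. We may then assume that, for all $g$ and $J$,
$$E(g\mid\mathcal B_J)=E\big(g\mid\mathcal B,(X_{P_j(z)})_{j\in J}\big).$$

Let $\nu$ be the regular conditional law of $(X_v)_{v\in K}$ given $\mathcal B$. It is a random probability measure on $\Sigma^K$, with the following properties.

**(N1) Invariance.** For $v\in K$ and a substitution $\sigma$, let $\nu'$ be the $\nu$-law of $(X_{v+\sigma u})_{u\in K}$. The distribution of $\nu'$ is absolutely continuous with respect to that of $\nu$. The two are equal if $\sigma$ is birational.

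Indeed, Lemma 1(a) gives $\nu'=T^v\sigma\nu$ as measure-valued functions on $\Omega$.

**(N2) Arrays.** Almost surely the following holds for all $v\in K$ and all algebraically independent $y,z\in K$. Put $X_{ij}=X_{v+P_i(y)+P_j(z)}$, and let $g_i$ be a bounded function of row $i$. For every $J$ and every proper subset $I\subset\{0,\dots,k\}$,
$$E_\nu\Big(\prod_{i\in I}g_i\ \Big|\ \text{columns in }J\Big)=\prod_{i\in I}E_\nu\big(g_i\mid(X_{ij})_{j\in J}\big).\tag{3}$$

To see this, take $v=0$ and the variables $y,z$ above. The columns in $J$ are $\mathcal B_J$-measurable. By induction, the rows in $I$ are conditionally independent over $\mathcal B_J$. By the choice of $X$ and Lemma 1(a),
$$E(g_i\mid\mathcal B_J)=E(g_i\mid\mathcal B,(X_{ij})_{j\in J}).$$
Disintegrating over $\mathcal B$ gives (3), and (N1) gives the general case. Exchanging $y$ and $z$ shows that the transposed array also satisfies (3).

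**(N3) Polynomial independence.** Let $t$ be free. Almost surely, any finite family of $X_v$ whose indices differ pairwise by nonconstant elements of $K'[t]$ is $\nu$-independent. This follows from Lemma 3.

**(N4) Recurrence.** For $v\in K$ and an algebraically independent finite tuple $(\mathbf a,\mathbf w)$ in $K$, consider the $\nu$-law of $(X_{v+r(\mathbf a,\mathbf w)})_r$, where $r$ runs over rational functions over $L$. Let $C$ be a universally measurable property of this law. Almost surely, whenever $C$ holds at $(v,\mathbf a,\mathbf w)$, it holds at $(v,\mathbf a,\mathbf w')$ for infinitely many disjoint tuples $\mathbf w'$ of free variables.

To prove this, fix disjoint tuples $\mathbf w_1,\mathbf w_2,\dots$ of free variables. Suppose first that $v=0$ and that $\mathbf a,\mathbf w$ consist of variables. The events for $\mathbf w$ and for the $\mathbf w_m$, $m$ large, are exchangeable by (N1), so Poincaré recurrence applies. The general case follows from (N1), since a substitution fixes all but finitely many $\mathbf w_m$.

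We use (N4) for countably many properties. Each is a Boolean combination of statements that certain $L^2$ functions exist. Such statements define analytic sets of measures, so they are universally measurable.

It remains to show that $X_{P_0(y)},\dots,X_{P_k(y)}$ are almost surely $\nu$-independent.

## 4. Arrays and exact relations

In this section $(X_{ij})_{0\le i,j\le k}$ is any array that, together with its transpose, satisfies (3). Taking $J=\emptyset$ shows that any $k$ rows are independent, as are any $k$ columns.

Let $Y_0,\dots,Y_k$ be $\Sigma$-valued random variables, any $k$ of which are independent. A **relation** on them is a tuple of unimodular functions $\phi_i(Y_i)$ with constant product. Each entry is taken modulo constant factors. Relations form a group.

**Lemma 4.** Distinct relations have orthogonal $i$th entries, for every $i$. Hence a relation is determined by any one entry, and there are countably many relations.

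*Proof.* Let $(\psi_i)$ be the quotient of two relations, and put $m_i=|\int\psi_i|$. Independence gives $m_i=\prod_{j\ne i}m_j$. So $m_i^2=\prod_jm_j$, and all the $m_i$ equal one number $m$ with $m=m^k$. Thus either $m=0$ or every $\psi_i$ is constant. ∎

Let $G_i=L^2(\text{row }i)$, $H_{ij}=L^2(X_{ij})$, and $W_i=H_{i1}\otimes\dots\otimes H_{ik}\subset G_i$. Let $\alpha_i$ and $\beta_i$ be the orthogonal projections of $G_i$ onto $H_{i0}$ and $W_i$. The form
$$\Gamma(g_0,\dots,g_k)=\int g_0\cdots g_k$$
satisfies $|\Gamma|\le\prod\|g_i\|_2$. By (3), for each $i$,
$$\Gamma(g_0,\dots,\alpha_ig_i,\dots,g_k)=\Gamma(\alpha_0g_0,\dots,\alpha_kg_k),\tag{4}$$
and the same holds for $\beta$. So either projection can be moved from any slot to any other.

**Lemma 5.** Suppose one column and one row carry relations whose entries at their common position are not orthogonal. Then both relations extend to a single array $(\phi_{ij})$ in which every row and every column is a relation.

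*Proof.* By symmetry, take column $0$ and row $0$. Normalize the column relation so that $\prod_i\phi_{i0}=1$. By (4),
$$\|\beta_i\phi_{i0}\|_2^2=\Gamma(\beta_0\phi_{00},\dots,\beta_k\phi_{k0})\quad\text{for every }i.$$
So these norms have a common value $\theta\le1$ with $\theta^2\le\theta^{k+1}$. The $0$th entry of the row relation lies in $W_0$, so $\theta>0$. Hence $\theta=1$, and $\phi_{i0}\in W_i$ for all $i$.

Fix $j\ge1$ and put $\eta_i=(X_{il})_{l\ne0,j}$. Regard $\phi_{i0}$ as a function of $(X_{ij},\eta_i)$. Column $j$ is independent of $(\eta_i)_i$. So for almost every value of $(\eta_i)_i$, the functions $\phi_{i0}(\cdot,\eta_i)$ form a relation on column $j$.

By Lemma 4, this relation is a countably valued function of $\eta_0$, and also of $\eta_1$. These are independent, so the relation is constant. Call it $(\overline{\phi_{ij}})_i$.

Now $\phi_{i0}\prod_{j\ge1}\phi_{ij}$ depends on none of the independent variables $X_{i1},\dots,X_{ik}$, so it is constant. Thus every row is a relation. Row $0$ is the given one, by Lemma 4. ∎

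Let $\mathcal N=\{g\in G_0:\Gamma(g,\cdot,\dots,\cdot)=0\}$ be the null space of $\Gamma$.

**Lemma 6.** If $\alpha_0\beta_0a\notin\mathcal N$ for some $a\in G_0$ of mean zero, then row $0$ carries a nontrivial relation.

*Proof.* *Step 1: central operators commute.* Consider any bounded multilinear form with at least three slots. Call an operator $M$ on slot $0$ *central* if, for each $i\ge1$, applying $M$ in slot $0$ has the same effect as applying some operator $M_i$ in slot $i$. Central operators preserve the null space. They commute modulo it, because
$$\Gamma(MM'g_0,g_1,g_2,\dots)=\Gamma(g_0,M_1g_1,M'_2g_2,\dots)=\Gamma(M'Mg_0,g_1,g_2,\dots).$$

By (4), $\alpha_0$ and $\beta_0$ are central. Being self-adjoint, they preserve $\mathcal N^\perp$ and commute there. Put $S=W_0\cap\mathcal N^\perp$. Then $\alpha_0|_S$ is the projection onto $H_{00}\cap S$. This range contains a nonzero function of mean zero, namely the component of $\alpha_0\beta_0a$ in $\mathcal N^\perp$.

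*Step 2: $S$ is a tensor product.* By (4), $W_0\cap\mathcal N$ is the null space of the restriction of $\Gamma$ to $W_0\times\dots\times W_k$. Its orthogonal complement in $W_0$ is $S$. Columns $1,\dots,k$ are independent, so this restriction is $\Gamma_1\otimes\dots\otimes\Gamma_k$, where $\Gamma_j$ is the form of column $j$. Therefore
$$S=S_1\otimes\dots\otimes S_k,$$
where $S_j\subset H_{0j}$ is the orthogonal complement of the null space of $\Gamma_j$.

*Step 3: the slices of $\alpha_0|_S$ commute.* Fix $j\ge1$. Write $W_i=H_{ij}\otimes W_i'$, $S=S_j\otimes S'$, and $\Gamma=\Gamma_j\otimes\Gamma'$ on these spaces. For $c\in S'$ and a bounded functional $\lambda$ on $S'$, define the *slice*
$$M_{c,\lambda}b=(1\otimes\lambda)\alpha_0(b\otimes c),\qquad b\in S_j.$$
If $\lambda=\Gamma'(\cdot,c_1,\dots,c_k)$, then (4) gives, for each $i\ge1$,
$$\begin{aligned}\Gamma_j(M_{c,\lambda}b_0,b_1,\dots,b_k)&=\Gamma(\alpha_0(b_0\otimes c),b_1\otimes c_1,\dots,b_k\otimes c_k)\\&=\Gamma(b_0\otimes c,\dots,\beta_i\alpha_i(b_i\otimes c_i),\dots)\\&=\Gamma_j(b_0,\dots,M_ib_i,\dots).\end{aligned}$$
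Here $M_ib$ is the contraction of $\beta_i\alpha_i(b\otimes c_i)$ against $\Gamma'(c,c_1,\dots,\cdot,\dots,c_k)$.

These slices are therefore central for $\Gamma_j$, whose null space in $S_j$ is zero. So they commute. Such functionals $\lambda$ span a dense subspace of the dual of $S'$, so all slices commute.

*Step 4: diagonalization.* The slices are the operators $U_{c'}^*U_c$, where $U_c:S_j\to H_{00}$ is $b\mapsto\alpha_0(b\otimes c)$. Take orthonormal bases $(b_m)$ of $S_j$ and $(g_l)$ of $H_{00}$. The products $b_m\overline{g_l}$ are orthonormal, so
$$\sum_{m,l}\Big|\int b_m\,c\,\overline{g_l}\Big|^2\le\|c\|_2^2.$$
Hence $U_c$ is compact.

The slices thus form a commuting family of compact operators closed under adjoints. So $S_j$ has an orthonormal basis diagonalizing them all. Doing this for each $j$ makes $\alpha_0|_S$ diagonal in the product basis.

By Step 1, some nonconstant basis vector $\phi_1\cdots\phi_k$ lies in $H_{00}$. Call its conjugate $\phi_0$. Each $\phi_j\in H_{0j}$ is a unit vector, and $\int\prod_j\phi_j=1$. Equality in Cauchy–Schwarz gives $\overline{\phi_j}=\prod_{l\ne j}\phi_l$. So $|\phi_j|^2$ is the same function for all $j$, and by independence it equals $1$. ∎

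## 5. Transporting relations

Fix $\nu$ satisfying the almost sure statements of §3. Let $\mathcal U$ be the group of unimodular functions in $L^\infty(\nu)$ modulo constants, written additively.

Let $y\in K\setminus L$ and $0\ne\phi\in\mathcal U$. Say that $(v,\phi)$ has **type** $(y,i)$ if $\phi$ is the $i$th entry of a relation on
$$\big(X_{v+P_j(y)-P_i(y)}\big)_{j=0}^k.$$
A pair having some type is a **character** at the *site* $v$. A **transport along $y$** replaces it by another entry of this relation, at the corresponding site. By Lemma 4, transports are well defined and reversible. At each site, a transport is the restriction of an injective homomorphism between subgroups of $\mathcal U$.

Fix a countable dense set $\mathcal D\subset C(\Sigma)$. Say that $f\in\mathcal D$ **labels** $(v,\phi)$ if $f(X_v)$ is at distance less than $1/2$, in $L^2(\nu)$, from a representative of $\phi$. Every character has a label. Characters with the same site and label are not orthogonal.

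**Lemma 7.**

(a) A character of type $(y,i)$ has type $(z,i)$ for infinitely many free variables $z$. A site and a label determine at most one character.

(b) If $y,z$ are algebraically independent, transports along $z$ preserve the type $(y,i)$ and commute with transports along $y$.

(c) Every transport preserves every type.

*Proof.* (a) By (N4), a label of the character also labels a character of type $(z,i)$ at the same site, for infinitely many $z$. If $z$ does not occur in $y$, Lemma 5 shows that the two characters are equal. Any two characters therefore have types given by distinct variables, and Lemma 5 gives the second assertion.

(b) Apply Lemma 5 to a character having both types, and read off the array.

(c) Suppose $(v',\phi')$ is a transport of $(v,\phi)$ along $y'$, and that $\phi$ has type $(y,i)$ but $\phi'$ does not. By (a), we can transport $\phi$ along a fresh variable $z$ to a character $(v'',\phi'')$ with $v''\ne v$. By (b), $\phi''$ has type $(y,i)$. The element $a=v''-v'$ depends on $z$, so $a$ and $y$ are algebraically independent.

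Choose labels $f',f''$ for $\phi',\phi''$. Consider the property that $f''$ labels a character of type $(y,i)$ at $v'+a$, while $f'$ labels no character of that type at $v'$. It holds by (a). By (N4), it holds with $y$ replaced by infinitely many variables $w$. For these $w$, the character $\phi''$ has type $(w,i)$ and $\phi'$ does not. This contradicts (b) once $w\ne z$ and $w$ does not occur in $y'$. ∎

Fix a character $(0,\phi)$. Let $\mathcal O$ be the set of characters reachable from it by transports, and $\mathcal O_0$ the subset at site $0$. Call $y$ **good** if $\phi$ has type $(y,0)$.

By Lemma 7(c), if one member of $\mathcal O$ has one type $(y,i)$, then all members have all the types $(y,0),\dots,(y,k)$. So for good $y$, transport from entry $0$ to entry $j$ is a permutation $\tau_{y,j}$ of $\mathcal O$. It displaces every site by $P_j(y)$.

Let $\Pi$ be the group generated by these permutations. Its elements of displacement zero induce a group $\Theta$ of permutations of $\mathcal O_0$.

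**Lemma 8.** The group $\Theta$ is abelian.

*Proof.* Let $\rho,\rho'$ be words in the $\tau_{y,j}^{\pm1}$ of displacement zero, and let $\psi\in\mathcal O_0$. Choose labels for $\psi$, $\rho\psi$, $\rho'\psi$ and $\rho'\rho\psi$. Consider the property that the word $\rho'$ can be applied to characters at site $0$ with the first two labels, and yields characters with the last two labels respectively.

By (N4), this also holds for a copy $\rho''$ of $\rho'$ written in variables not occurring in $\rho$. By Lemma 7(a), $\rho''$ agrees with $\rho'$ on $\psi$ and $\rho\psi$. In particular its steps are good. By Lemma 7(b), it commutes with $\rho$. Hence
$$\rho'\rho\psi=\rho''\rho\psi=\rho\rho''\psi=\rho\rho'\psi.\qquad∎$$

The group of all maps $\mathcal O_0\to\mathcal U$ is a $\mathbb Z[\Theta]$-module under precomposition. Each $\pi\in\Pi$ gives such a map $[\pi]$, by applying $\pi$ and forgetting the site. The cyclic module generated by $[\pi]$ depends only on the displacement $w$ of $\pi$. Call it $\mathcal M_w$. These modules have three properties.

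**(M1)** All the $\mathcal M_w$ are free of rank one over a single nonzero commutative ring $\mathcal R$.

Indeed, transports are restrictions of injective homomorphisms. So for $\psi\in\mathcal O_0$, we have $\sum_\theta n_\theta\,\pi\theta\psi=0$ if and only if $\sum_\theta n_\theta\,\theta\psi=0$. All the $[\pi]$ therefore have the same annihilator, which is proper because $\phi\ne0$. Let $\mathcal R$ be the quotient of $\mathbb Z[\Theta]$ by it.

**(M2)** If $y$ is good, then $\mathcal M_w\subset\sum_{j=1}^k\mathcal M_{w+P_j(y)}$.

This holds because $[\pi]+\sum_{j\ge1}[\tau_{y,j}\pi]=0$.

**(M3)** If finitely many $X_w$ are $\nu$-independent, the sum of the corresponding $\mathcal M_w$ is direct.

This holds because a product of independent unimodular functions is constant only if each factor is.

## 6. The dimension count

We now finish the proof of Proposition 2. Suppose that, with positive probability, $X_{P_0(y)},\dots,X_{P_k(y)}$ are not $\nu$-independent.

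**A character exists.** The last $k$ of these variables are independent. So for some $g\in\mathcal D$, the function $a=g(X_0)-\int g(X_0)\,d\nu$ has nonzero conditional expectation on them with positive probability. For each free variable $y$, put
$$a_y=E_\nu\big(E_\nu(a\mid X_{P_1(y)},\dots,X_{P_k(y)})\mid X_0\big).$$
Use the inner product of $L^2(\nu)$, averaged over $\nu$. The $a_y$ are bounded and, by (N1), all have the same positive inner product with $a$. By Bessel's inequality they are not pairwise orthogonal. So for some distinct $y,z$, we have $\langle a_y,a_z\rangle_\nu\ne0$ with positive probability.

In the array $X_{ij}=X_{P_i(y)+P_j(z)}$, this says that $a_z=\alpha_0\beta_0a$ correlates with a function of $X_{10},\dots,X_{k0}$. Thus $a_z\notin\mathcal N$, and Lemma 6 applies. Consequently there is $f\in\mathcal D$ such that the event
$$C(z):\quad f\text{ labels a character of type }(z,0)\text{ at site }0$$
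has some probability $\delta>0$.

**Many good parameters.** Choose distinct $a_1,\dots,a_q\in L$, with $q\ge1$, that include all the finite poles. Take distinct free variables $t,s_0,\dots,s_q$. For $\mathbf n\in[N]^q$, put
$$A_{\mathbf n}=t+\sum_{l=1}^qn_la_ls_l,\qquad B_{\mathbf n}=s_0+\sum_{l=1}^qn_ls_l,\qquad y_{\mathbf n}=A_{\mathbf n}/B_{\mathbf n}.$$
The substitution $t\mapsto y_{\mathbf n}$ is birational, so $C(y_{\mathbf n})$ has probability $\delta$. With positive probability, at least $\delta N^q$ of these events occur. By Lemma 7(a) they all concern the same character $(0,\phi)$.

Fix such a $\nu$. We obtain $G\subset[N]^q$, of size $m\ge\delta N^q$, with $y_{\mathbf n}$ good for all $\mathbf n\in G$.

Put $Q_0=R_0=0$. For $\mathbf j\in\{0,\dots,k\}^G$, consider the displacement
$$w_{\mathbf j}=\sum_{\mathbf n\in G}Q_{j(\mathbf n)}(y_{\mathbf n})+\sum_{\mathbf n\in G}R_{j(\mathbf n)}(y_{\mathbf n}).$$

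**The finite poles contribute few values.** Let $Z$ be the set of values of the second sum. We have
$$\frac1{y_{\mathbf n}-a_l}=\frac{B_{\mathbf n}}{A_{\mathbf n}-a_lB_{\mathbf n}},$$
and the denominator on the right does not depend on $n_l$. So the polar part of $R_j$ at $a_l$, evaluated at $y_{\mathbf n}$, is a polynomial in $n_l$ of bounded degree. Its coefficients lie in $K$ and depend only on $j$, $l$ and the other $q-1$ coordinates of $\mathbf n$.

Every element of $Z$ is therefore an integer combination, with coefficients of size $N^{O(1)}$, of a fixed set of $O(N^{q-1})$ elements of $K$. Hence
$$\log|Z|=O(N^{q-1}\log N).\tag{5}$$

**The pole at infinity gives many independent sites.** Let $r$ be the number of distinct polynomials among $Q_1,\dots,Q_k$. By (2), the set $\mathcal Q=\{Q_0,\dots,Q_k\}$ has $r+1$ elements. For $\epsilon\in\mathcal Q^G$, put $v_\epsilon=\sum_{\mathbf n}\epsilon_{\mathbf n}(y_{\mathbf n})$, a polynomial in $t$.

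Let $\epsilon\ne\epsilon'$, and let $e\ge1$ be the largest degree of any $\epsilon_{\mathbf n}-\epsilon'_{\mathbf n}$. The coefficient of $t^e$ in $v_\epsilon-v_{\epsilon'}$ is $\sum_{\mathbf n}c_{\mathbf n}B_{\mathbf n}^{-e}$, with $c_{\mathbf n}\in L$ not all zero. It is nonzero because its terms have distinct poles in $s_0$.

For each $\epsilon$, some $w_{\mathbf j}$ lies in $v_\epsilon+Z$. So there is $\zeta\in Z$ such that at least $(r+1)^m/|Z|$ of the $v_\epsilon+\zeta$ have the form $w_{\mathbf j}$. By (N3), (M1) and (M3), the module
$$\mathcal M=\sum_{\mathbf j}\mathcal M_{w_{\mathbf j}}$$
contains a free $\mathcal R$-module of rank at least $(r+1)^m/|Z|$.

**The module has few generators.** Apply (M2) to remove the zero coordinates of $\mathbf j$ one at a time. This shows that $\mathcal M$ is generated by the $\mathcal M_{w_{\mathbf j}}$ with $\mathbf j\in\{1,\dots,k\}^G$. These $w_{\mathbf j}$ take at most $r^m|Z|$ values.

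Over a nonzero commutative ring, a module with $b$ generators contains no free module of rank $b'>b$. Otherwise lifting would give an injection $\mathcal R^{b'}\to\mathcal R^b$, which is impossible. Therefore
$$(1+1/r)^{\delta N^q}\le|Z|^2.$$
This contradicts (5) for large $N$. Proposition 2 and Theorem A are proved. ∎

## 7. Proof of Theorem B

We use Peluse's degree lowering [Pe], in the form of [PP]. From now on we argue along a sequence of putative counterexamples with $p\to\infty$, and $\gg1$ means bounded below along that sequence.

We show by induction on $l$ that the formula holds uniformly when $f_{l+1},\dots,f_k$ are additive characters. For $l=0$ this follows from linear independence and the Weil bound [Bo]: $\mathbb E_ye_p(R(y))=O(p^{-1/2})$ for nonconstant rational $R$ of bounded degree.

Let $l\ge1$. The formula is trivial if all $f_i$ with $i\ne l$ are constant. Splitting off means, we may therefore assume $\prod_{i\ne l}\mathbb Ef_i=0$. We must show $\Lambda_P=o(1)$. Put
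$$G_y(x)=\prod_{i\ne l}f_i(x+P_i(y)-P_l(y)),\qquad D=\mathbb E_yG_y.$$
By induction, all Fourier coefficients of $D$ are $o(1)$, so $\|D\|_{U^2}=o(1)$.

Suppose $|\Lambda_P|\gg1$. Replacing $f_l$ by $\overline D$ gives the value $\|D\|_2^2\gg1$. By Theorem A, some Gowers norm of $D$ of bounded order is $\gg1$. To reach a contradiction it suffices to show, for $s\ge1$, that
$$\|D\|_{U^{s+2}}\gg1\quad\Longrightarrow\quad\|D\|_{U^{s+1}}\gg1.$$

The hypothesis gives a set $\mathcal H\subset\mathbb F_p^s$ of density $\gg1$ and frequencies $\xi(\mathbf h)$ with
$$|\mathbb E_x\Delta_{\mathbf h}D(x)e_p(\xi(\mathbf h)x)|\gg1\qquad(\mathbf h\in\mathcal H).$$
Insert phases to remove the absolute values, and average over $\mathbf h$. Expand the factor $D(x+\sum h_m)$ as an average of the $G_y$. The other copies of $D$ form a cylinder product in $\mathbf h$, so (1) gives
$$\mathbb E_{\mathbf h^0,\mathbf h^1}\prod_\omega1_{\mathcal H}(\mathbf h^\omega)\,\big|\mathbb E_{x,y}\Delta_{\mathbf h^1-\mathbf h^0}G_y(x)\,e_p(x\,\partial\xi)\big|\gg1,$$
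where $\partial\xi=\sum_\omega(-1)^{s-|\omega|}\xi(\mathbf h^\omega)$.

The inner average is a value of $\Lambda_P$ with an additive character in slot $l$ and constants in the later slots. By induction it is $o(1)$ unless $\partial\xi=0$. Fix a suitable $\mathbf h^1$. Then, on a subset of $\mathcal H$ of density $\gg1$, $\xi$ agrees with a sum $\xi'$ of functions each omitting a coordinate. By (1) again,
$$\begin{aligned}1&\ll\mathbb E_{\mathbf h}|\mathbb E_x\Delta_{\mathbf h}D(x)e_p(\xi'(\mathbf h)x)|^2=\mathbb E_{u,x,\mathbf h}\Delta_{\mathbf h}\Delta_uD(x)\,e_p(\xi'(\mathbf h)u)\\&\le\mathbb E_u\|\Delta_uD\|_{U^s}\le\|D\|_{U^{s+1}}^2.\qquad∎\end{aligned}$$

## 8. Proofs of Theorem C and Corollary D

Call $F:\mathbb F_p\to\mathbb C$ **$s$-tame** if $F(h_1+\dots+h_s)$ is a convex combination of cylinder products. This class is closed under products, conjugation and affine changes of variable, and it grows with $s$. By (1), $|\mathbb EFg|\le\|g\|_{U^s}$ for $s$-tame $F$.

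**Lemma 9.** If $F_a$ is $s$-tame for each $a$ in a set of $q$ points of $\mathbb P^1(\mathbb F_p)$, then
$$\mathbb E_y\prod_aF_a(u_a(y))=\prod_a\mathbb EF_a+o_{q,s}(1).$$

*Proof.* First let $\Psi(y)=\prod_{l=1}^rF_l(1/(y-b_l))$, with $r$ bounded, each $F_l$ $s$-tame, and arbitrary $b_l\in\mathbb F_p$. We claim that $\widehat\Psi(\xi)=o(1)$ uniformly for $\xi\ne0$.

Write $y=A/B$, where
$$A=t+\sum_{l\le r,\,m\le s}b_lh_{lm},\qquad B=t'+\sum_{l\le r,\,m\le s}h_{lm}.$$
With the other variables fixed, $1/(y-b_l)$ is an affine function of $h_{l1}+\dots+h_{ls}$. So wherever the denominators are nonzero, $\Psi(A/B)$ is a convex combination of cylinder products in $(h_{lm})$. By (1),
$$|\widehat\Psi(\xi)|^{2^{rs}}\le\Big|\mathbb E\,e_p\Big(\xi\sum_\omega(-1)^{|\omega|}A_\omega/B_\omega\Big)\Big|+O(1/p).$$
The phase is affine in $t$, with slope $\xi\sum_\omega(-1)^{|\omega|}/B_\omega$. This slope is a nonzero rational function of bounded degree, so the right side is $O(1/p)$. This proves the claim.

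Put $\Psi_0=\Psi-\mathbb E\Psi$. For bounded $j\ge0$ and $\mathbf h\in\mathbb F_p^j$, the function $\Delta_{\mathbf h}\Psi_0$ is a bounded linear combination of constants and functions of the same form as $\Psi$. Hence
$$\|\Delta_{\mathbf h}\Psi_0\|_{U^2}^4=|\mathbb E\Delta_{\mathbf h}\Psi_0|^4+o(1).$$
Averaging over $\mathbf h$ shows that $\|\Psi_0\|_{U^{j+1}}=o(1)$ implies $\|\Psi_0\|_{U^{j+2}}=o(1)$. Thus $\|\Psi_0\|_{U^s}=o(1)$, and $\mathbb EF\Psi=\mathbb EF\,\mathbb E\Psi+o(1)$ for every $s$-tame $F$.

Finally, a Möbius change of variable moves one of the given points to $\infty$. It replaces each $u_a$ by an invertible affine function of some $u_{a'}$. The lemma follows by induction on $q$. ∎

Fix $s\ge2$. Let $\mathcal T_0$ be the set of $1$-bounded functions. Let $\mathcal T_{r+1}$ consist of the functions
$$F(x)=\mathbb E_{\mathbf h\in\mathbb F_p^s}\prod_{0\ne\omega\in\{0,1\}^s}g_\omega(x+\omega\cdot\mathbf h),\qquad g_\omega\in\mathcal T_r.$$

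**Lemma 10.** Fix $r$.

(a) If $f$ is $1$-bounded and $\|f\|_{U^s}\gg1$, then $|\mathbb EfF|\gg1$ for some $F\in\mathcal T_r$.

(b) If $r\ge(sd+1)^d$, $F\in\mathcal T_r$ and $Q$ is a polynomial of degree at most $d$, then $F\circ Q$ is $sd$-tame.

*Proof.* Statement (a) for a given $r$ implies the following replacement principle, a form of what Manners [Ma] calls stashing. Let $\ell(g)=\mathbb EgD$ with $|D|\le2$. Suppose that, for $1$-bounded $g$, $|\ell(g)|\gg1$ forces $\|g\|_{U^s}\gg1$. If $|\ell(g)|\gg1$ for some such $g$, then $\ell(\overline D/2)\gg1$. Hence $\|D\|_{U^s}\gg1$, and so $|\ell(F)|\gg1$ for some $F\in\mathcal T_r$.

(a) For $r=0$, take $F=\overline f$. To pass from $r$ to $r+1$, consider the cube average defining $\|f\|_{U^s}^{2^s}$. It is controlled by the $U^s$ norm at each vertex. Replace the functions at the nonzero vertices, one at a time, by members of $\mathcal T_r$.

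(b) We claim that, for $l\le r$ and any constant $c$, $F(c+H_1+\dots+H_l)$ is a convex combination of products of $1$-bounded functions, each involving fewer than $s$ of the $H_m$. This is trivial if $l<s$. Otherwise substitute $h_m\mapsto h_m-H_m$, for $m\le s$, in the definition of $F$. Each $g_\omega$ then involves only a proper subsum, and induction on $r$ proves the claim.

Take the $H_m$ to be the nonconstant terms of $Q(z_1+\dots+z_{sd})$. There are at most $(sd+1)^d$ of them, and any $s-1$ of them together omit some $z_i$. ∎

*Proof of Theorem C.* Merging factors on both sides, we may assume that $0$ and the $Q_j\circ u_{a_j}$ have nonconstant differences. They then form an admissible family.

Theorem A controls both sides in each slot $j\ge1$. For the right side, fix the $y_a$ with $a\ne a_j$ and absorb the corresponding factors into $f_0$.

Suppose the two sides differ by $\gg1$. Apply the replacement argument to their difference in slots $1,\dots,k$ in turn. At each step Theorem A, applied to $\overline D/2$, supplies a bounded $s$, and we take $r=(sd+1)^d$. The difference remains $\gg1$.

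By Lemma 10(b), the functions
$$u\mapsto\prod_{j:\,a_j=a}f_j(x+Q_j(u))$$
are now tame of bounded order, for every $x$ and $a$. Applying Lemma 9 for each $x$ shows that the difference is $o(1)$, a contradiction. ∎

*Proof of Corollary D.* By Theorem C it suffices to bound its right side from below when every $f_j=1_A$.

Write $Q_j(u)=\sum_{e=1}^dc_{je}u^e$. Index the coordinates of $\mathbb Z^D$ by the pairs $(a,e)$, where $a$ runs over the distinct $a_j$ and $1\le e\le d$. Let $\mathbf q_j(m)$ have coordinate $c_{je}m^e$ at $(a_j,e)$, and zero elsewhere.

The multidimensional polynomial Szemerédi theorem [BL] gives $M$ such that every subset of $[M]^D$ of density at least $\delta/2$ contains
$$\mathbf n,\quad\mathbf n+\mathbf q_1(m),\quad\dots,\quad\mathbf n+\mathbf q_k(m)$$
for some $\mathbf n$ and some $1\le m\le M$. There are finitely many coincidence patterns among the $a_j$, so $M$ is bounded in terms of $\delta$ and the $Q_j$.

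For at least a $\delta/2$ proportion of the tuples $(x,(y_a))$, the set
$$\Big\{\mathbf n\in[M]^D:\ x+\sum_{a,e}n_{ae}y_a^e\in A\Big\}$$
has density at least $\delta/2$. For each such tuple, some choice of $(\mathbf n,m)$ makes $(x+\sum n_{ae}y_a^e,(my_a))$ a configuration counted by the right side of Theorem C. For fixed $(\mathbf n,m)$ and $p>M$, this change of variables is a bijection. The right side is therefore at least $\delta/(2M^{D+1})$. ∎
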